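\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\e}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\oo}{o}
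\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\makeatletter
\renewcommand{\section}{\@startsection{section}{1}{0mm}{-2\baselineskip}{1\baselineskip}{\normalfont\large\scshape\centering}}
\renewcommand{\subsection}{\@startsection{subsection}{2}{0mm}{-\baselineskip}{-0.6em}{\normalfont\itshape}}
\makeatother

\title{A short proof of fixed energy universality\\ for generalized Wigner matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short, self-contained proof of the theorem of Bourgade, Erd\H{o}s, Yau and Yin that the bulk correlation functions of symmetric and Hermitian generalized Wigner matrices are universal at fixed energy. Earlier proofs rest on the relaxation of Dyson Brownian motion, or on classifying the solutions of a holonomic system derived from the loop equations. We test the loop equation against ratios of characteristic polynomials that are bounded by one, and identify their expectations by a single Feynman--Kac formula.
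\end{abstract}

\tableofcontents

\section{Introduction}

The Wigner--Dyson--Mehta conjecture \cite{Meh} predicts that, on the scale of their mean spacing, the eigenvalues of a large matrix with independent entries are correlated like those of the Gaussian ensemble with the same symmetry. There are several ways to make this precise. One can study the correlation functions around a given energy ({\it fixed energy universality}), average them over a short interval of energies, or follow a gap with a given label. This paper concerns the first formulation.

For Hermitian Wigner matrices it was obtained from explicit formulas for ensembles with a Gaussian component \cite{Joh,EPRSY,TV}. In the symmetric class, the relaxation of Dyson Brownian motion first gave the averaged statement \cite{ESY,EYY}. The fixed energy theorem for generalized Wigner matrices of both classes is due to Bourgade, Erd\H{o}s, Yau and Yin \cite{BEYY}. Their proof homogenizes the difference of two coupled Dyson Brownian motions, using rigidity, level repulsion and parabolic H\"older regularity. It then needs a mesoscopic central limit theorem, a reverse heat flow and a Green function comparison. The dynamical part was later extended to short times \cite{LSY} and much simplified \cite{Bou}, and the moment assumption was weakened \cite{Agg}.

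A proof without dynamics was recently found by Bourgade and Huang \cite{BH}, whose work is the closest to ours. They show that the microscopic loop equations characterize the $\mathrm{Sine}_\beta$ process for rational $\beta$. For Wigner matrices these equations follow quickly from the local law, so the difficulty lies in the characterization. To prove it, they observe that expected ratios of characteristic polynomials, with $n$ factors of exponent $1$ and $m$ of exponent $-\beta/2$, solve a deformed Calogero--Moser--Sutherland system. They obtain the asymptotics of these ratios from sub-Gaussian concentration, show by a Gr\"obner basis argument that the system has $2^{n+m}$ independent solutions, describe all of them at infinity, and select the relevant one. They also point out that a variance profile requires a form of quantum unique ergodicity. Guionnet, Huang and Wang \cite{GHW} supplied such an input for polynomials of Wigner matrices, through a two-resolvent local law.

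Here we prove the full theorem of \cite{BEYY}, starting like \cite{BH} from the loop equation, but without the characterization theorem or the classification behind it. The main point is the choice of observables. We put all spectral parameters on one vertical line, and pair each numerator with a denominator farther from the real axis. The resulting ratio is bounded by one, so no exponential moments or asymptotics are needed. The loop equation shows that its expectation is translation invariant in the limit and solves $\cL\Phi=\Phi$, where $\cL$ generates a real diffusion. A bounded solution is then determined by its boundary values. On the boundary one numerator cancels one denominator, so uniqueness follows by induction.

This argument is Section \ref{sec:univ}, and it is the new part of the paper. The rest derives the loop equation by known methods, credited where they are used. We include all proofs, down to the weak local law that we need. The only result taken from random matrix theory is the classical limit of the Gaussian correlation functions at the origin.

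\medskip
{\it Convention.} The constants $c,C>0$ do not depend on $N$. We write $X\prec Y$, or $X=\OO_\prec(Y)$, if for all $\e,L>0$ we have $\P(|X|>N^\e Y)\le N^{-L}$ for large $N$, uniformly in matrix indices and other deterministic parameters. We use this only for variables bounded by $N^C$, so such estimates pass to expectations. The Hilbert--Schmidt norm is $\|M\|_{\HS}=(\Tr MM^*)^{1/2}$.

\section{Main result and outline of the proof}

\subsection{The ensembles and the theorem.} The matrices under study are the following.

\begin{definition}\label{def:wig}
A generalized Wigner matrix is a real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) matrix $H=H_N$ of size $N$ with independent centered entries $h_{ij}$, $i\le j$, such that $S_{ij}:=\E|h_{ij}|^2$ and $T_{ij}:=\E h_{ij}^2$ satisfy:
\begin{enumerate}
\item[(i)] $\sum_i S_{ij}=1$ for all $j$;
\item[(ii)] $c/N\le S_{ij}\le C/N$ for all $i,j$;
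\item[(iii)] if $\beta=2$, then $|T_{ij}|\le(1-c)S_{ij}$ for $i\ne j$.
\end{enumerate}
\end{definition}

\noindent We assume that for some $p>4$,
\begin{equation}\label{moment}
\sup_{i,j,N}\E|\sqrt N h_{ij}|^p<\infty .
\end{equation}
This covers the setting of \cite{BEYY}. There $p$ is large (the value $p=10$ is indicated). In the Hermitian case $\Re h_{ij}$ and $\Im h_{ij}$ are there uncorrelated with comparable variances, so that $T_{ij}=\var\Re h_{ij}-\var\Im h_{ij}$ satisfies (iii).

Let $\lambda_1,\dots,\lambda_N$ be the eigenvalues of $H$, let $\rho_k^{(N)}$ be the $k$-th marginal of their symmetrized law, and let $\varrho(x)=\frac1{2\pi}\sqrt{(4-x^2)_+}$. For the GOE and the GUE, $\varrho(0)^{-k}\rho^{(N)}_k(\bv/(N\varrho(0)))$ converges locally uniformly in $\bv\in\R^k$; see \cite{Meh,DG}. We call the limit $\rho_k^{(\beta)}(\bv)$. It is unchanged if the GOE is scaled so that $S_{ij}=(1+\delta_{ij})/(N+1)$, and then both Gaussian ensembles satisfy Definition \ref{def:wig}.

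\begin{theorem}[Universality at fixed energy]\label{thm:main}
Let $H$ be a generalized Wigner matrix satisfying \eqref{moment}. Let $k\ge1$, $\kappa>0$, and let $O:\R^k\to\R$ be continuous with compact support. Then, uniformly in $|E|\le2-\kappa$,
\[
\lim_{N\to\infty}\frac1{\varrho(E)^k}\int O(\bv)\,\rho_k^{(N)}\Big(E+\frac{\bv}{N\varrho(E)}\Big)\rd\bv=\int O(\bv)\,\rho_k^{(\beta)}(\bv)\,\rd\bv .
\]
\end{theorem}

To obtain the uniformity, we let $E=E_N$ be an arbitrary sequence in $[-2+\kappa,2-\kappa]$. We set
\[
\theta:=\frac2\beta\in\{1,2\},\qquad \nu:=N\pi\varrho(E),\qquad x_\al:=\nu(\lambda_\al-E),\qquad s_0:=\frac{E}{2\pi\varrho(E)},
\]
and write $\partial_\al=\partial/\partial x_\al$. The microscopic characteristic polynomial and Stieltjes transform are
\begin{equation}\label{defs}
\zeta(z):=e^{-s_0z}\prod_{\al}(x_\al-z),\qquad s(z):=-\frac{\zeta'(z)}{\zeta(z)}=s_0+\sum_\al\frac1{x_\al-z}.
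\end{equation}
Note that $|\zeta(\ii y)|$ is an increasing function of $|y|$ for real $y$.

\subsection{Outline of the proof.} After a truncation of the entries, there are four steps.

\medskip\noindent{\it First step. The loop equation.} Let $P:=s^2+1+(\theta-1)s'$. Integration by parts in the entries gives, for suitable functions $F$ of the spectrum,
\[
\E\big[P(z)F\big]=\theta\,\E\sum_\al\frac{\partial_\al F}{x_\al-z}+\oo(1).
\]
The variance profile drops out by a weak form of quantum unique ergodicity. The other steps use nothing about the matrix except this equation, which also bounds the moments of $s$.

\medskip\noindent{\it Second step. Translation invariance.} For $z=\ii R$ with $R$ large, the vector field on the right side, multiplied by $-\ii R$, is close to the generator of translations. The variables $RP(\ii R)$ are almost orthogonal for well separated $R$, so their average over many scales is small. Hence translations do not change expectations in the limit. This is why no energy average is needed.

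\medskip\noindent{\it Third step. A Feynman--Kac formula.} Take $n$ disjoint intervals in $\R\setminus\{0\}$. To each attach the factor $\zeta(\ii y)/\zeta(\ii y')$, where $y$ is the endpoint closer to $0$ and $y'$ is the other one. Let $D$ be the limiting difference between the expectations of their product in two ensembles. The loop equation at the smallest positive endpoint reads $\cL D=D$, where $\cL$ generates a diffusion of the endpoints. By the second step, the endpoints may be allowed to cross the origin. The diffusion then stops only when an interval shrinks to a point, and there $D=0$ by induction on $n$. Since $D$ is bounded, it vanishes.

\medskip\noindent{\it Fourth step. Correlation functions.} Short intervals give the joint moments of $s$ on the imaginary axis. These determine the correlation functions.

\section{The loop equation}\label{sec:loop}

Unless stated otherwise, $H$ is from now on a generalized Wigner matrix such that, for a fixed $\delta\in(0,1/8]$,
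\begin{equation}\label{bounded}
|h_{ij}|\le CN^{-\delta},\qquad \E|h_{ij}|^3\le CN^{-3/2}.
\end{equation}
Appendix \ref{app:trunc} provides the reduction to this case.

\subsection{Resolvent estimates.} Let $G(w)=(H-w)^{-1}$ and $m(w)=\int(x-w)^{-1}\varrho(x)\rd x$, so that $w+m=-1/m$ and $|m|\le1$. We will often use the Ward identity $GG^*=G^*G=\Im G/\Im w$. The following weak local law is proved in Appendix \ref{app:law}.

\begin{lemma}\label{lem:law}
Fix $\e>0$. Simultaneously for all $w=E+\ii y$ with $N^{-1+\e}\le|y|\le2$,
\begin{equation}\label{entry}
\max_{i,j}|G_{ij}-m\delta_{ij}|\prec N^{-\delta}+(N|y|)^{-1/2}.
\end{equation}
Uniformly in $N^{-1+2\delta}\le|y|\le1$ and in deterministic $b\in\CC^N$ with $\|b\|_\infty\le1$,
\begin{equation}\label{aver}
\E\Big|\frac1N\sum_ib_i(G_{ii}-m)\Big|^2\prec N^{-4\delta}.
\end{equation}
\end{lemma}

For $1/N\le\eta\le1$ let $K_\eta:=|H-E-\ii\eta|^{-1}$, and let $K:=K_{1/N}$. As quadratic forms,
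\begin{equation}\label{Kint}
K_\eta\le5+5\int_\eta^1\Im G(E+\ii y)\frac{\rd y}y .
\end{equation}
Indeed, at an eigenvalue $\lambda$ the left side is at most $1/d$, where $d=\max(|\lambda-E|,\eta)$. If $d\le1/2$, the integral over $[d,2d]$ is at least $1/(5d)$.

Since $y\Im G_{ii}(E+\ii y)$ increases with $y$, and $\e$ is arbitrary in \eqref{entry}, we have $\Im G_{ii}(E+\ii y)\prec1$ simultaneously for $1/N\le y\le1$. By \eqref{Kint} and the Ward identity,
\begin{equation}\label{Kii}
(K_\eta)_{ii}\prec1,\qquad (K_\eta^2)_{ii}\prec\eta^{-1}.
\end{equation}

Let $M^\sharp$ denote either $M$ or its transpose $M^{\rm t}$, and define
\[
\Lambda_\eta(A):=\big\|K_\eta^{1/2}A(K_\eta^\sharp)^{1/2}\big\|_{\HS},\qquad \Lambda(A):=\Lambda_{1/N}(A).
\]
Suppose that $U=f(H)$ and $V=g(H)$, for possibly random functions $f,g$, and that $|U|,|V|\le K_\eta$. Then $K_\eta^{-1}U$ and $K_\eta^{-1}V$ are contractions commuting with $K_\eta$, so
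\begin{equation}\label{factor}
UAV^\sharp=K_\eta^{1/2}Z(K^\sharp_\eta)^{1/2}\quad\text{with}\quad\|Z\|_{\HS}\le\Lambda_\eta(A).
\end{equation}
The next estimate is the form of quantum unique ergodicity that we need. It is proved in Section \ref{sec:two}.

\begin{proposition}\label{prop:que}
Let $A$ be deterministic and diagonal, with $\|A\|\le C$. Assume that either
\begin{enumerate}
\item[(a)] $\Tr A=0$ and $M^\sharp=M$, or
\item[(b)] $\beta=2$ and $M^\sharp=M^{\rm t}$.
\end{enumerate}
Then $\E\Lambda(A)^2\prec N^{2-2\delta}$, uniformly in $A$.
\end{proposition}

\subsection{Integration by parts.} We use the cumulant expansion of \cite{KKP}, to second order only. All functions of $H$ below are rational in the $N^2$ entries. We differentiate them as if the entries were unrelated variables, so that $\partial_{ij}G_{kl}=-G_{ki}G_{jl}$ in both symmetry classes. Set
\[
\cD_{ij}:=S_{ij}\partial_{ji}+T_{ij}\partial_{ij}.
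\]
Given $i,j$ and $\tau\in[0,1]$, let $H^\tau$ be the matrix $H$ with $h_{ij}$ and $h_{ji}$ replaced by $\tau h_{ij}$ and $\tau h_{ji}$.

\begin{lemma}\label{lem:ibp}
Fix $i$, and let $\Gamma\ge1$ be deterministic. Assume that for each $j$ the first and second derivatives of $f_j$ in $h_{ij},h_{ji}$ are $\OO_\prec(\Gamma)$ at $H^\tau$, simultaneously in $\tau$. Then
\[
\sum_j\E\,h_{ij}f_j=\sum_j\E\,\cD_{ij}f_j+\OO_\prec(N^{-1/2}\Gamma).
\]
\end{lemma}

\begin{proof}
For $j\ne i$ we have $f_j(H)=(f_j+h_{ij}\partial_{ij}f_j+h_{ji}\partial_{ji}f_j)(H^0)+\OO_\prec(|h_{ij}|^2\Gamma)$. Since $H^0$ is independent of $h_{ij}$, this gives $\E\,h_{ij}f_j=\E\,\cD_{ij}f_j(H^0)+\OO_\prec(N^{-3/2}\Gamma)$. Replacing $H^0$ by $H$ costs $\OO_\prec(N^{-1}\Gamma\,\E|h_{ij}|)$, which is of the same order. For $j=i$ the terms on both sides are $\OO_\prec(\Gamma/N)$.
\end{proof}

To check the hypothesis, let $\Re w=E$ and $|\Im w|\ge c/N$. Then $|G|\le CK$, so $|G_{kl}|\le C(K_{kk}K_{ll})^{1/2}\prec1$. The resolvent $G^\tau$ of $H^\tau$ satisfies $G^\tau=G+G(H-H^\tau)G^\tau$, and $H-H^\tau$ has at most two nonzero entries, of size $\OO(N^{-\delta})$. This gives the first of the following bounds; the second follows by the Schwarz inequality and the Ward identity:
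\begin{equation}\label{Gtau}
G^\tau_{kl}\prec1,\qquad\big(G^\tau(w_1)\,M\,G^\tau(w_2)^\sharp\big)_{kl}\prec\frac{\|M\|}{|\Im w_1\Im w_2|^{1/2}}.
\end{equation}
Both hold simultaneously for all $\tau$ and all matrices $M$.

\subsection{The equation on the microscopic scale.} An {\it observable} is a polynomial in finitely many of the quantities
\[
s(\ii y),\qquad s'(\ii y),\qquad \zeta(\ii y)/\zeta(\ii y'),\qquad\text{where } y,y'\in\R,\quad 0<|y|\le|y'|.
\]
The polynomial and the points $y,y'$ do not depend on $N$. The complex conjugate of an observable is again an observable. Recall that $P=s^2+1+(\theta-1)s'$.

\begin{proposition}\label{prop:loop}
For any observable $F$ and any fixed $z\in\ii\R\setminus\{0\}$,
\begin{equation}\label{loop}
\E\big[P(z)F\big]=\theta\,\E\sum_\al\frac{\partial_\al F}{x_\al-z}+\oo(1).
\end{equation}
\end{proposition}

\begin{proof}
Write $G_z=G(E+z/\nu)$ and $(\nabla F)_{ij}=\partial_{ji}F$. We have $s(z)=s_0+\nu^{-1}\Tr G_z$, and
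\[
\nabla s(z)=-\nu^{-1}G_z^2,\qquad\nabla s'(z)=-2\nu^{-2}G_z^3,\qquad\nabla\frac{\zeta(z)}{\zeta(z')}=\frac{\zeta(z)}{\zeta(z')}(G_z-G_{z'}).
\]
The ratios occurring in $F$ are bounded by $1$ for every Hermitian matrix. By \eqref{Gtau}, the entries of $\nu^{1-k}G_z^k$ are $\OO_\prec(1)$ for each $k\ge1$, also at $H^\tau$. Hence $F$ and its first two derivatives are $\OO_\prec(1)$ at $H^\tau$. Moreover, $\nabla F$ is a random function of $H$ with $|\nabla F|\le\OO_\prec(1)K$.

Let $G=G_z$ and $m_N=N^{-1}\Tr G$. We multiply the identity $1+(E+z/\nu)m_N=N^{-1}\sum_{i,j}h_{ij}G_{ji}$ by $F$ and apply Lemma \ref{lem:ibp} with $\Gamma=1$:
\begin{equation}\label{raw}
\E\big[(1+Em_N)F\big]=\frac1N\sum_{i,j}\E\Big[-S_{ij}G_{ii}G_{jj}F+S_{ij}G_{ji}(\nabla F)_{ij}+T_{ij}G_{ji}(\nabla F-FG)_{ji}\Big]+\oo(1).
\end{equation}

We now remove $S$ and $T$. Let $A_j=\diag(NS_{ij}-1)_{i\le N}$, which is traceless, and let $V$ be $\nabla F$ or $\nabla F-FG$. By \eqref{factor} and \eqref{Kii},
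\[
\frac1N\sum_{i,j}S_{ij}G_{ji}V_{ij}-\frac{\Tr GV}{N^2}=\frac1{N^2}\sum_j(GA_jV)_{jj}\prec\frac1{N^2}\sum_j\Lambda(A_j).
\]
The expectation of the right side is $\OO_\prec(N^{-\delta})$ by Proposition \ref{prop:que}(a). This treats the second term in \eqref{raw}. For $\beta=1$ it also treats the third, since $T=S$ and $V$ is symmetric. For $\beta=2$ the third term is the expectation of $N^{-2}\sum_j(GA'_jV^{\rm t})_{jj}$, where $A'_j=\diag(NT_{ij})_{i\le N}$. It is $\OO_\prec(N^{-\delta})$ in the same way, by Proposition \ref{prop:que}(b).

For the first term we write
\[
\frac1N\sum_{i,j}S_{ij}G_{ii}G_{jj}-m_N^2=\frac1N\sum_jG_{jj}\,\frac{\Tr A_jG}N .
\]
Let $\eta=N^{-1+\delta}$ and $G'=G(E+\ii\eta)$. By \eqref{entry}, $N^{-1}\Tr A_jG'\prec N^{-\delta/2}$. By the resolvent identity and \eqref{Kii},
\[
|\Tr A_j(G-G')|\le C\eta\,\big|\Tr\big(K^{1/2}A_jK^{1/2}\cdot K^{-1}GG'\big)\big|\le C\eta\,\Lambda(A_j)\|G'\|_{\HS}\prec N^{\delta/2}\Lambda(A_j).
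\]
Hence $\E|N^{-1}\Tr A_jG|\prec N^{-\delta/2}$, and \eqref{raw} becomes
\[
\E\Big[\Big(1+Em_N+m_N^2+\frac{\theta-1}{N^2}\Tr G^2\Big)F\Big]=\frac\theta{N^2}\,\E\Tr(G\,\nabla F)+\oo(1).
\]
Divide by $(\pi\varrho(E))^2=1-E^2/4$. This gives \eqref{loop}, because $m_N+E/2=\pi\varrho(E)s(z)$, $\Tr G^2=\nu^2s'(z)$ and $\Tr(G\,\nabla F)=\nu^2\sum_\al\partial_\al F/(x_\al-z)$.
\end{proof}

\section{Proof of universality}\label{sec:univ}

A {\it configuration} is a vector $\by=(y_1<\dots<y_{2n})$ such that none of the $n$ intervals $[y_{2j-1},y_{2j}]$ contains $0$. Let $q_b=1$ if $y_b$ is the endpoint of its interval closer to $0$, and $q_b=-1$ otherwise. Define the observable
\begin{equation}\label{Pi}
\Pi(\by):=\prod_{b=1}^{2n}\zeta(\ii y_b)^{q_b},\qquad\text{which satisfies}\qquad|\Pi|\le1,\qquad\partial_{y_b}\Pi=-\ii q_b\,s(\ii y_b)\,\Pi .
\end{equation}
The main step is the following comparison.

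\begin{lemma}\label{lem:key}
Let $H$ and $\widetilde H$ be generalized Wigner matrices with the same $\beta$, both satisfying \eqref{bounded}. Let $\Pi$ and $\widetilde\Pi$ be defined from them at energies $E_N$ and $\widetilde E_N$ in $[-2+\kappa,2-\kappa]$. Then $\E\,\Pi(\by)-\E\,\widetilde\Pi(\by)\to0$ for every configuration $\by$.
\end{lemma}

We also need moment bounds. From \eqref{defs},
\begin{equation}\label{ward}
\sum_\al\frac1{|x_\al-\ii y|^2}=\frac{\Im s(\ii y)}y .
\end{equation}
Together with $s(z)-s(\ii)=(z-\ii)\sum_\al(x_\al-z)^{-1}(x_\al-\ii)^{-1}$, this gives the deterministic bounds
\begin{equation}\label{harnack}
|s(z)|\le C_z|s(\ii)|\quad(z\notin\R),\qquad|s(\ii u)|\le\frac{|s(\ii)|}u\quad(0<u\le1),
\end{equation}
where $C_z$ is locally bounded. For the second one we used $|x-\ii u|\ge u|x-\ii|$.

\begin{lemma}\label{lem:mom}
For each $k\ge1$ there is $C_k$ such that $\limsup_{N}\E|s(\ii y)|^k\le C_k$ for every fixed $y\ge1$.
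\end{lemma}

We first deduce the theorem from these two lemmas.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Consider two ensembles as in Lemma \ref{lem:key}. Call a statistic {\it universal} if the difference of its two expectations tends to $0$.

Let $u\in\R\setminus\{0\}$. For $v/u\ge1$ the function $f(v)=\zeta(\ii u)/\zeta(\ii v)$ satisfies $|f|\le1$, $f'=\ii s(\ii v)f$ and $f''=-(s'+s^2)(\ii v)f$. By Taylor's formula and \eqref{harnack},
\[
\frac1{\ii\e u}\Big(\frac{\zeta(\ii u)}{\zeta(\ii(1+\e)u)}-1\Big)=s(\ii u)+\OO\big(\e(1+|s(\ii)|^2)\big).
\]
Multiply these identities for distinct $u_1,\dots,u_n$. For small $\e>0$ the left side is a fixed linear combination of observables \eqref{Pi}, so it is universal. Letting $N\to\infty$ and then $\e\to0$, we see from Lemma \ref{lem:mom} that $\prod_js(\ii u_j)$ is universal.

The functions $\E\prod_js(z_j)-\E\prod_j\widetilde s(z_j)$ are holomorphic on $(\CC\setminus\R)^n$. They are locally bounded, uniformly in $N$, by \eqref{harnack} and Lemma \ref{lem:mom}. Every limit point vanishes when the $z_j$ are distinct and purely imaginary, hence everywhere. By Montel's theorem, $\prod_js(z_j)$ is universal for all $z_j\notin\R$.

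It follows that $\prod_j\sum_\al f_j(x_\al)$ is universal when each $f_j$ is a linear combination of Poisson kernels $\Im(x-z)^{-1}$. Such combinations approximate any $f\in C_c(\R)$ in the norm $\|f\|_*=\sup_x(1+x^2)|f(x)|$: take Riemann sums for the Poisson integral of $f$ at a small height. Since $|\sum_\al f(x_\al)|\le\|f\|_*|s(\ii)|$, the product is universal for all $f_j\in C_c(\R)$. By inclusion--exclusion,
\[
\Sigma_O:=\sum_{\al_1,\dots,\al_k\ \text{distinct}}O(x_{\al_1}/\pi,\dots,x_{\al_k}/\pi)
\]
is universal for $O=f_1\otimes\dots\otimes f_k$. The number $\cN$ of points $x_\al$ in $[-L,L]$ is at most $(1+L^2)|s(\ii)|$, so it has bounded moments. By the Stone--Weierstrass theorem, $\Sigma_O$ is universal for all $O\in C_c(\R^k)$.

Now suppose that $H$ satisfies \eqref{moment} instead of \eqref{bounded}. Lemma \ref{lem:trunc} gives a matrix $\widehat H$ satisfying \eqref{bounded} which differs from $H$ in $\cR$ upper triangular entries, where $\E e^{\cR}\to1$. The rank of $H-\widehat H$ is at most $2\cR$, so $\cN\le\widehat\cN+4\cR$ by interlacing. For $L$ large enough, depending on $O$, the Schwarz inequality gives
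\[
\E|\Sigma_O-\widehat\Sigma_O|\le2\|O\|_\infty\,\E\big[(\widehat\cN+4\cR)^k\mathbf 1_{\cR\ge1}\big]\to0 .
\]
Thus $\Sigma_O$ is universal for any two ensembles of the same class that satisfy \eqref{moment}.

Take the second ensemble to be Gaussian, with $\widetilde E_N=0$. The expression under the limit in Theorem \ref{thm:main} equals $\frac{N^k(N-k)!}{N!}\E\,\Sigma_O$, and the prefactor tends to $1$. As the sequence $E_N$ is arbitrary, the theorem follows.
\end{proof}

\subsection{Moment bounds: proof of Lemma \ref{lem:mom}.} The choice of test function comes from \cite{BMP}; see also \cite{BH}. Write $s=s(\ii y)$ and $Q=s^2+1$, and apply \eqref{loop} with $z=\ii y$ and $F=Q^{k-1}\overline Q{}^k$. We have $|\partial_\al F|\le4k|s||Q|^{2k-2}|x_\al-\ii y|^{-2}$. Since $y\ge1$, both $|s'(\ii y)|$ and $\sum_\al|x_\al-\ii y|^{-3}$ are at most $|s|$, by \eqref{ward}. Therefore
\[
\E|Q|^{2k}\le\E\big[|s||Q|^{2k-1}+8k|s|^2|Q|^{2k-2}\big]+\oo(1).
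\]
As $|s|^2\le1+|Q|$, the expression in brackets is at most $\frac12|Q|^{2k}+C_k$. The lemma follows. \qed

\subsection{Translation invariance.} The next argument is in the spirit of Mermin and Wagner \cite{MW}: a translation costs little when it is spread over many scales. See \cite{Leb} for translation invariance in the two-dimensional log-gas.

\begin{lemma}\label{lem:trans}
For every configuration $\by$ we have $\sum_b\partial_{y_b}\E\,\Pi(\by)\to0$.
\end{lemma}

\begin{proof}
We have $\partial_\al\Pi=\Pi\sum_bq_b(x_\al-\ii y_b)^{-1}$ and $\sum_bq_b=0$. Hence
\[
\sum_b\partial_{y_b}\Pi=-\ii\sum_\al\partial_\al\Pi,\qquad|\partial_\al\Pi|\le\frac C{|x_\al-\ii|^2}.
\]
Below, $R,R'\ge1$ are fixed as $N\to\infty$, and the constants $C$ do not depend on them. With $J_R:=-\ii RP(\ii R)/\theta$, the loop equation reads
\begin{equation}\label{loopR}
\E[J_RF]=\E\sum_\al\frac{-\ii R}{x_\al-\ii R}\,\partial_\al F+\oo(1).
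\end{equation}
We use it twice, each time together with Lemma \ref{lem:mom} and the following consequence of \eqref{ward}:
\[
\sum_\al\frac1{|x_\al-\ii R||x_\al-\ii R'|}\le\Big(\frac{|s(\ii R)||s(\ii R')|}{RR'}\Big)^{1/2}.
\]
First take $F=\Pi$. Since $\frac{-\ii R}{x-\ii R}=1-\frac x{x-\ii R}$,
\begin{equation}\label{first}
\Big|\E[J_R\Pi]-\E\sum_\al\partial_\al\Pi\Big|\le C\,\E\sum_\al\frac1{|x_\al-\ii R||x_\al-\ii|}+\oo(1)\le\frac C{\sqrt R}+\oo(1).
\end{equation}
Next take $F=\overline{J_{R'}}$. From the definition of $P$ we have $|\partial_\al F|\le2(1+|s(\ii R')|)/|x_\al-\ii R'|$, so
\begin{equation}\label{second}
\big|\E[J_R\overline{J_{R'}}]\big|\le C\sqrt{R/R'}+\oo(1).
\end{equation}
Let $J=\frac1M\sum_{j=1}^MJ_{4^j}$. By \eqref{second}, used with $R\le R'$, we get $\E|J|^2\le C/M+\oo(1)$. Averaging \eqref{first} over the same scales and using $|\Pi|\le1$, we obtain
\[
\limsup_{N\to\infty}\Big|\E\sum_\al\partial_\al\Pi\Big|\le\frac C{\sqrt M}.
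\]
Since $M$ is arbitrary, the lemma is proved.
\end{proof}

\subsection{The Feynman--Kac argument: proof of Lemma \ref{lem:key}.} We use induction on the number $n$ of intervals; for $n=0$ we have $\Pi=1$. Reflecting a configuration in $0$ conjugates $\Pi$, so we may assume that some interval is positive. Let $y_a$ be the smallest positive endpoint, so that $q_a=1$. We fix $a$ and work on the open set
\[
\cW_a:=\{y_1<\dots<y_{a-1}<0<y_a<\dots<y_{2n}\}.
\]

\noindent{\it Step 1: The equation.} Write $s_b=s(\ii y_b)$ and $s_a'=s'(\ii y_a)$. By partial fractions and \eqref{Pi},
\[
\sum_\al\frac{\partial_\al\Pi}{x_\al-\ii y_a}=\Big(s_a'+\sum_{b\ne a}q_b\frac{s_a-s_b}{\ii(y_a-y_b)}\Big)\Pi=s'_a\Pi+\sum_{b\ne a}\frac{q_b\partial_{y_a}\Pi-\partial_{y_b}\Pi}{y_a-y_b}.
\]
Also $\partial_{y_a}^2\Pi=(s_a'-s_a^2)\Pi$, so that $P(\ii y_a)\Pi=\Pi-\partial_{y_a}^2\Pi+\theta s_a'\Pi$. In \eqref{loop} with $z=\ii y_a$ and $F=\Pi$, the terms $\theta s'_a\Pi$ cancel, and we are left with
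\begin{equation}\label{pde}
\cL\,\E\Pi=\E\Pi+\oo(1),\qquad\cL:=\partial_{y_a}^2+\theta\sum_{b\ne a}\frac{q_b\partial_{y_a}-\partial_{y_b}}{y_a-y_b}.
\end{equation}
This is the linearization found in \cite{BH}. We need it at the single point $y_a$, which leaves us free to choose the other exponents.

By \eqref{Pi}, \eqref{harnack}, Cauchy's estimates and Lemma \ref{lem:mom}, all derivatives of $\E\Pi-\E\widetilde\Pi$ are locally bounded on $\cW_a$, uniformly in $N$. Let $D$ be any subsequential limit in $C^\infty_{\rm loc}(\cW_a)$. It suffices to show that $D=0$. By \eqref{pde} and Lemma \ref{lem:trans},
\begin{equation}\label{Dprop}
|D|\le2,\qquad\cL D=D,\qquad\sum_b\partial_{y_b}D=0.
\end{equation}
Let $\cW:=\{y_1<\dots<y_{2n}\}$. For $\by\in\cW$, the numbers $t$ such that $\by-(t,\dots,t)\in\cW_a$ form a nonempty interval. So $D$ extends to a smooth translation invariant function on $\cW$. The extension still satisfies \eqref{Dprop}, with the same $a$ and $q_b$, because $\cL$ commutes with translations.

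\medskip\noindent{\it Step 2: The boundary condition.} Let $g_+=y_{a+1}-y_a$ and $g_-=y_a-y_{a-1}$, with $g_-=\infty$ if $a=1$. We claim that
\begin{equation}\label{bdry}
|D(\by)|\le\frac{Cg_+}{\min(g_-,1)}\qquad\text{for all }\by\in\cW\text{ with }g_+\le\tfrac12 .
\end{equation}
Translate $\by$ so that $y_a=\frac12\min(g_-,1)$. Then $\by\in\cW_a$ and $y_{a+1}\le1$. Let $\by'$ be the configuration without the interval $[y_a,y_{a+1}]$. By \eqref{Pi} and \eqref{harnack},
\[
|\Pi(\by)-\Pi(\by')|\le\int_{y_a}^{y_{a+1}}|s(\ii u)|\,\rd u\le\frac{g_+}{y_a}|s(\ii)|,
\]
and likewise for $\widetilde\Pi$. The induction hypothesis for $\by'$ and Lemma \ref{lem:mom} give \eqref{bdry}.

\medskip\noindent{\it Step 3: The diffusion.} Fix $\by\in\cW$. Let $Y$ be the diffusion with generator $\cL$ started at $\by$:
\begin{equation}\label{sde}
\rd Y_a=\sqrt2\,\rd B+\theta\sum_{b\ne a}\frac{q_b}{Y_a-Y_b}\,\rd t,\qquad\rd Y_b=\frac{\theta\,\rd t}{Y_b-Y_a}\quad(b\ne a),
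\end{equation}
where $B$ is a standard Brownian motion. Write $g_\pm(t)$ for the gaps of $Y(t)$. As long as these stay bounded away from $0$, the drifts are bounded, and the $Y_b$ with $b\ne a$ cannot meet, since they solve the same Lipschitz differential equation. So the solution continues in $\cW$ until $g_+$ or $g_-$ approaches $0$.

The second possibility does not occur. Indeed,
\[
\frac{q_b}{Y_a-Y_b}=\frac{(-1)^{|a-b|-1}}{|Y_a-Y_b|}.
\]
On each side of $a$ these terms alternate in sign, decrease in size and start with a positive one. So the drift of $Y_a$ is nonnegative. For $a>1$, the drift of $g_-$ is therefore at least $\theta/g_-\ge1/g_-$. Let $r$ solve $\rd r=\sqrt2\,\rd B+\rd t/r$ with $r(0)=g_-(0)$. The difference $r-g_-$ is continuously differentiable and decreases whenever it is positive, so $g_-\ge r$. Finally, $r/\sqrt2$ is a Bessel process of dimension two, that is, the modulus of a planar Brownian motion, and it never reaches $0$. For $a=1$ we set $r=\infty$.

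Fix $t>0$ and $0<\e<\min(g_+(0),\frac12)$. Let $\sigma$ be the minimum of $t$ and the first time at which $g_+=\e$. By the above, $Y$ is defined on $[0,\sigma]$. By It\^o's formula and \eqref{Dprop}, the process $e^{-u}D(Y(u))$ stopped at $\sigma$ is a bounded local martingale, hence a martingale. Using $|D|\le2$ when $\sigma=t$, and \eqref{bdry} otherwise, we get
\[
|D(\by)|=\big|\E\,e^{-\sigma}D(Y(\sigma))\big|\le2e^{-t}+\E\min\Big(2,\ \frac{C\e}{\min(\inf_{[0,t]}r,\,1)}\Big).
\]
The last term tends to $0$ with $\e$, by dominated convergence. Letting $t\to\infty$ afterwards gives $D(\by)=0$. \qed

\medskip\noindent{\it Remark 1.} Lemma \ref{lem:trans} is essential here. For $\beta=2$ and $n=1$, the function $(y_2-y_1)e^{-y_1-y_2}$ is bounded on $\{0<y_1<y_2\}$, solves $\cL D=D$, and vanishes at $y_1=y_2$.

\medskip\noindent{\it Remark 2.} After a linear time change, \eqref{sde} describes the driving function and force points of an $\mathrm{SLE}_{2\beta}(\rho)$ process \cite{LSW} with weights $\rho_b=2q_b$. Reading equations like \eqref{pde} as martingale conditions is standard in that subject \cite{BB}. We use no result about SLE.

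\section{A mesoscopic estimate for two resolvents}\label{sec:two}

This section proves Proposition \ref{prop:que}. Bounding eigenvector overlaps by a trace of two resolvents is the method of \cite{CES}. The fact that a mesoscopic bound in expectation suffices for loop equations is used in \cite{GHW}. Here every error term is bounded by $\Lambda_\eta$ itself, so that one integration by parts is enough.

If $v\in\CC^N$ has mean zero, then so does $Sv$, and $(Sv)_i=\sum_j(S_{ij}-c/N)v_j$. Hence Definition \ref{def:wig} gives, for large $N$,
\begin{equation}\label{gap}
\|Sv\|_\infty\le(1-c)\|v\|_\infty\quad\text{if }\sum_iv_i=0,\qquad\quad\|T^{\rm t}\|_{\infty\to\infty}\le1-\frac c2\quad\text{if }\beta=2 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:que}]
Write $A=\diag(a_i)$, and set
\[
\eta=N^{-1+2\delta},\qquad\omega=N^{1-3\delta},\qquad X=\big(\E\Lambda_\eta(A)^2\big)^{1/2}.
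\]
The quantity $\Tr(M_1AM_2^\sharp A^*)$ is increasing in each of the positive matrices $M_1,M_2$, and equals $\Lambda_\eta(A)^2$ when both are $K_\eta$. Since $K\le N\eta K_\eta$, we have $\Lambda(A)\le N^{2\delta}\Lambda_\eta(A)$. So it suffices to prove $X\prec\omega$.

For $k=1,2$ let $w_k=E+\ii y_k$ with $\eta\le|y_k|\le1$. Put $G_k=G(w_k)$, $m_k=m(w_k)$ and $W=G_1AG_2^\sharp$. We will show that, uniformly in $y_1,y_2$,
\begin{equation}\label{twores}
\E\Tr WA^*\prec\omega^2+\omega X .
\end{equation}
To conclude from this, insert \eqref{Kint} for both factors $K_\eta$ in $\Lambda_\eta(A)^2$. The terms with at most one integral are $\OO_\prec(N)$. The double integral is covered by \eqref{twores}, since $2\ii\Im G(w)=G(w)-G(\bar w)$. Thus $X^2\prec\omega^2+\omega X$, which gives $X\prec\omega$.

\medskip\noindent{\it First step: integration by parts.} Let $(V,V')=(S,T)$ in case (a) and $(V,V')=(T,S)$ in case (b). In both cases
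\[
\cD_{ij}W_{ji}=-S_{ij}(G_1)_{jj}W_{ii}-V_{ij}(G_2)_{ii}W_{jj}-\big(T_{ij}(G_1)_{ji}+V'_{ij}(G_2^\sharp)_{ji}\big)W_{ji}.
\]
By \eqref{gap}, the vector $b:=-m_1\sum_{l\ge0}(m_1m_2V^{\rm t})^l\,\bar a$ satisfies $\|b\|_\infty\le C$. Since $w_1+m_1=-1/m_1$, it solves
\[
(w_1+m_1)b+m_2V^{\rm t}b=\bar a .
\]
From $(H-w_1)W=AG_2^\sharp$ we have $\sum_jh_{ij}W_{ji}-w_1W_{ii}=a_i(G_2)_{ii}\prec1$. Take expectations and apply Lemma \ref{lem:ibp}, where $\Gamma=1/\eta$ by \eqref{Gtau}. Then multiply by $b_i$ and sum over $i$. The result is
\begin{equation}\label{afteribp}
|\E\Tr WA^*|\le\E|\Tr\Delta W|+\frac CN\,\E\Big[\big(\|G_1\|_{\HS}+\|G_2\|_{\HS}\big)\|W\|_{\HS}\Big]+\OO_\prec\Big(N+\frac{\sqrt N}\eta\Big),
\end{equation}
where $\Delta$ is the diagonal matrix with entries
\[
\Delta_{ii}=b_i\sum_jS_{ij}\big((G_1)_{jj}-m_1\big)+\sum_jb_jV_{ji}\big((G_2)_{jj}-m_2\big).
\]

\noindent{\it Second step: the error terms.} The last term of \eqref{afteribp} is $\OO_\prec(\omega^2)$, because $\delta\le1/8$.

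As $|G_k|\le K_\eta$, the factorization \eqref{factor} applies to $W$. It gives $\|W\|_{\HS}\le\Lambda_\eta(A)/\eta$, while $\|G_k\|_{\HS}\prec(N/\eta)^{1/2}=N^{1-\delta}$ by \eqref{Kii}. So the middle term is $\OO_\prec(1+\omega X)$.

For the first term, \eqref{factor}, the Schwarz inequality and \eqref{Kii} give
\[
|\Tr\Delta W|^2\le\Lambda_\eta(A)^2\,\Tr\big(K_\eta^\sharp\Delta K_\eta\Delta^*\big)\le\Lambda_\eta(A)^2\sum_i|\Delta_{ii}|^2(K_\eta^2)_{ii}\prec\Lambda_\eta(A)^2\,\frac{\|\Delta\|_{\HS}^2}\eta .
\]
By \eqref{aver}, $\eta^{-1}\E\|\Delta\|_{\HS}^2\prec N^{1-4\delta}/\eta=\omega^2$. So the first term is also $\OO_\prec(1+\omega X)$, and \eqref{twores} follows.
\end{proof}

\appendix

\section{The local law}\label{app:law}

When all moments of $\sqrt Nh_{ij}$ are bounded, Lemma \ref{lem:law} is a weak form of the usual local semicircle law \cite{EKYY,AEK}. We give the standard proof in order to cover \eqref{bounded}. The first part follows \cite{EYY,EKYYsparse}, and the second is a simple case of the method of \cite{HKR}.

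We may assume $y>0$. In the range considered, $|m|\ge c$ and $|1-m^2|=|m||w^2-4|^{1/2}\ge c$. Treating constant vectors and mean zero vectors separately, we get from \eqref{gap}
\begin{equation}\label{stab}
\|(1-m^2S)^{-1}\|_{\infty\to\infty}\le C .
\end{equation}
We use the martingale Bernstein inequality \cite{Fre} in the following form. Let $\xi_1,\dots,\xi_N$ be independent and centered, with $|\xi_k|\le CN^{-\delta}$ and $\E|\xi_k|^2\le C/N$. Let $c_k$ be a function of $\xi_1,\dots,\xi_{k-1}$. Then, for deterministic $A_1,A_2$,
\begin{equation}\label{bern}
\max_k|c_k|\prec A_1,\quad\frac1N\sum_k|c_k|^2\prec A_2^2\qquad\Longrightarrow\qquad\sum_kc_k\xi_k\prec N^{-\delta}A_1+A_2 .
\end{equation}

\begin{proof}[Proof of \eqref{entry}]
Let $\psi=N^{-\delta}+(Ny)^{-1/2}$, $v_i=G_{ii}-m$ and $\Omega=\max_{i,j}|G_{ij}-m\delta_{ij}|$. Let $G^{(i)}$ be the resolvent of the minor without row and column $i$, and put $u_j=\sum_kh_{ik}G^{(i)}_{kj}$. For indices $j,k,l$ different from $i$, the Schur complement formula gives
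\begin{equation}\label{schur}
G_{ij}=-G_{ii}u_j,\qquad G_{kj}=G^{(i)}_{kj}-G_{ki}u_j,\qquad\frac1{G_{ii}}=h_{ii}-w-\sum_{k,l}h_{ik}G_{kl}^{(i)}h_{li}.
\end{equation}

Condition on the minor, and suppose that the entries of $G^{(i)}$ are bounded by $2$. By the Ward identity, its rows and columns have squared norm at most $2/y$. So \eqref{bern} gives $u_j\prec\psi$, and also $\sum_{l<k}G^{(i)}_{kl}h_{li}\prec\psi$. Applying \eqref{bern} again with the latter sums as coefficients, we find that the terms $l<k$ of the double sum in \eqref{schur} contribute $\OO_\prec(\psi)$. The terms $l>k$ are treated symmetrically. The terms $l=k$ contribute $\sum_kS_{ik}G^{(i)}_{kk}+\OO_\prec(N^{-\delta})$, by \eqref{bern} with $\xi_k=N^\delta(|h_{ik}|^2-S_{ik})$.

Let $\Xi$ be the event that all entries of $G$ and of the $G^{(i)}$ are bounded by $2$. On $\Xi$ we have shown that $1/G_{ii}=1/m-(Sv)_i+\OO_\prec(\psi)$, and therefore
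\begin{equation}\label{self}
G_{ij}\prec\psi\quad(i\ne j),\qquad v_i=mG_{ii}(Sv)_i+\OO_\prec(\psi).
\end{equation}
For $y=2$ the event $\Xi$ always holds and $|mG_{ii}|\le1/4$, so $\Omega\prec\psi$.

For general $y$, suppose that $\Omega\le c_0$ for a small constant $c_0$. Then $\Xi$ holds, by the first two identities in \eqref{schur}. Equation \eqref{self} reads $(1-m^2S)v=\OO(\|v\|_\infty^2)+\OO_\prec(\psi)$, and \eqref{stab} gives $\Omega\,\mathbf 1_{\Omega\le c_0}\prec\psi$. By a union bound this holds simultaneously on a grid of values of $y$ with mesh $N^{-3}$. Now $\psi\le N^{-c}$, and $\Omega$ is $2N^2$-Lipschitz in $y$. So the bound $\Omega\prec\psi$ passes from each grid point to the next, starting at $y=2$, and to the points between them.
\end{proof}

\begin{proof}[Proof of \eqref{aver}]
Here $\psi\le2N^{-\delta}$. Let $Y=N^{-1}\sum_ib_iv_i$. By \eqref{entry} and $HG=1+wG$,
\[
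e_i:=\sum_j\big(h_{ij}G_{ji}+S_{ij}G_{jj}G_{ii}\big)=1+\Big(-\frac1m+(Sv)_i\Big)(m+v_i)=-\frac{((1-m^2S)v)_i}m+\OO_\prec(N^{-2\delta}).
\]
So $Y=N^{-1}\sum_ic_ie_i+\OO_\prec(N^{-2\delta})$, where the vector $(c_i)=-m(1-m^2S)^{-1}b$ is bounded by \eqref{stab}.

With $B=\diag(b_i)$ and $G^*=G(\bar w)$, we have $\partial_{ij}\overline Y=-N^{-1}(G^*B^*G^*)_{ji}$. The bounds \eqref{Gtau} rely only on \eqref{entry}, and they allow us to apply Lemma \ref{lem:ibp} to $f_j=G_{ji}\overline Y$ with $\Gamma=1$:
\[
\E\,e_i\overline Y=\sum_j\E\big[-T_{ij}G_{ji}^2\overline Y+G_{ji}\cD_{ij}\overline Y\big]+\OO_\prec(N^{-1/2}).
\]
By the Ward identity, $\sum_j|T_{ij}||G_{ji}|^2\prec(Ny)^{-1}\le N^{-2\delta}$, and
\[
\frac1N\sum_{i,j}|G_{ji}||\cD_{ij}\overline Y|\le\frac C{N^3}\|G\|_{\HS}\|G^*B^*G^*\|_{\HS}\prec\frac1{(Ny)^2}\le N^{-4\delta}.
\]
Hence $\E|Y|^2\prec N^{-2\delta}\E|Y|+N^{-4\delta}+N^{-1/2}$. As $\delta\le1/8$, this proves \eqref{aver}.
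\end{proof}

\section{Truncation}\label{app:trunc}

We truncate the entries in a way that preserves their means and covariances exactly.

\begin{lemma}\label{lem:trunc}
Let $H$ be a generalized Wigner matrix satisfying \eqref{moment}. On an extension of the probability space there is a generalized Wigner matrix $\widehat H$, with the same $\beta$, $S$ and $T$, which satisfies \eqref{bounded} and for which $\cR:=\#\{i\le j:\widehat h_{ij}\ne h_{ij}\}$ satisfies $\E e^{\cR}\to1$.
\end{lemma}

\begin{proof}
Since $p>4$, we can choose $\delta\in(0,1/8]$ so that $\gamma:=N^{-p(1/2-\delta)}=\oo(N^{-2})$. We treat the entries $h=h_{ij}$, $i\le j$, independently, and view each as a vector in $\R$ or $\R^2$.

Let $B$ be the union of $\{|h|>N^{-\delta}\}$ and an independent event of probability $\gamma$. Markov's and Jensen's inequalities give
\[
\gamma\le\P(B)\le C\gamma,\qquad r^2:=\E\big(|h|^2\,\big|\,B\big)\le\big(\gamma^{-1}\E|h|^p\big)^{2/p}\le CN^{-2\delta}.
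\]
Let $\mu$ and $\Sigma$ be the mean and covariance matrix of $h$ given $B$, and let $\chi$ be a vector of independent random signs, independent of everything else. Set $\widehat h=\mu+\Sigma^{1/2}\chi$ on $B$, and $\widehat h=h$ otherwise.

Then $\widehat h$ has the same mean and covariance as $h$. On $B$ we have $|\widehat h|\le3r$, and $r^3\P(B)\le\E|h|^3$, so \eqref{bounded} holds. Finally, $1\le\E e^{\cR}\le(1+C\gamma)^{N^2}\to1$.
\end{proof}

\end{document}
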